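\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{propn}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cory}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem*{eg}{Example}
\newcommand\F{\mathbb F}
\newcommand\Z{\mathbb Z}
\newcommand\la{\lambda}
\newcommand\bla{\boldsymbol\lambda}
\newcommand\A{\mathcal A}
\newcommand\hA{\widehat{\mathcal A}}
\newcommand\Hom{\operatorname{Hom}}
\newcommand\End{\operatorname{End}}
\newcommand\Ind{\operatorname{Ind}}
\newcommand\Res{\operatorname{Res}}

\title{The irreducible Specht modules for\\Iwahori--Hecke algebras and Ariki--Koike algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We classify the irreducible Specht modules for Ariki--Koike algebras of every level, over every field, for all non-zero parameters with $q\neq1$. In particular, this settles the problem for Iwahori--Hecke algebras of type $B$. Along the way we complete the classification in type $A$, by proving the conjectures of Fayers--Mathas and Fayers--Lyle for $q=-1$.
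\end{abstract}

\section{Introduction}

Let $\F$ be a field, and let $q\in\F\setminus\{0,1\}$ have multiplicative order $e$. The Iwahori--Hecke algebra $\A_n$ of the symmetric group has a Specht module for each partition of $n$, and the Ariki--Koike algebra $\mathcal H_n$ of level $\ell$ has a Specht module for each $\ell$-tuple of partitions of total size $n$. Levels $1$ and $2$ give the Hecke algebras of types $A$ and $B$. This paper determines which of these modules are irreducible.

In type $A$ the answer is known for $e>2$ \cite{jm,l1,f1,f2,jlm,l2}. For $e=2$ there is a conjecture of Fayers and Mathas in characteristic zero, and a conjecture of Fayers and Lyle in characteristic $p$. Both are stated in \cite{fl2}. The conjectured conditions are known to be necessary \cite{f3,fl2}. Their sufficiency was known for certain families, such as rectangles in characteristic zero (an observation of Mathas; see \cite{f3}), and by computer for $p=3,5,7$ \cite{fl2}.

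The study of type $B$ was begun by Fayers \cite{fb}, who solved the case $e=\infty$, reduced the case $e=2$ to type $A$, and left open both the range $2<e<\infty$ and the higher levels. For $e=\infty$ in characteristic zero, all levels are covered by the work of Leclerc, Nazarov and Thibon \cite{lnt} on products of evaluation modules. Specht modules labelled by regular multipartitions can be handled with the sum formula of James and Mathas \cite{jm2}, and core blocks in type $B$ are studied by Lyle \cite{l3}. Joint work of Fayers and Sutton on type $B$ is announced in \cite{su}. It may overlap with special cases of our results, but we know of no complete classification for $2<e<\infty$.

We prove two theorems. Theorem \ref{main} treats every level and every $e$. It says that a Specht module is irreducible exactly when its components label irreducible Specht modules in type $A$ and each pair of components passes the $e=\infty$ test of \cite{fb} for every lift of the parameters; there is one further condition when $e=2$. Theorem \ref{main2} proves both of the type $A$ conjectures. Together with the known results in type $A$, these theorems give a combinatorial criterion in all cases.

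Both proofs show that a Specht module is self-dual by deforming it over a two-dimensional base and checking in codimension one, a device familiar from the theory of highest weight covers \cite{r1}. The first proof also relies on a theorem of Kang, Kashiwara, Kim and Oh \cite{kkko}, and the second on tilting modules for quantum general linear groups.

Section \ref{back} collects background material. Section \ref{redsec} contains the reduction to type $A$, and Section \ref{e2sec} deals with type $A$ when $e=2$.

\section{Background and basic results}\label{back}

Irreducibility of a Specht module is unaffected by field extension, so we take $\F$ to be algebraically closed. We write $p$ for its characteristic, with $p=\infty$ in characteristic zero.

\subsection{Hecke algebras and Specht modules}

The algebra $\A_n$ has generators $T_1,\dots,T_{n-1}$, subject to the braid relations and $(T_i-q)(T_i+1)=0$. Given $Q_1,\dots,Q_\ell\in\F^\times$, the algebra $\mathcal H_n$ has a further generator $T_0$, which commutes with $T_2,\dots,T_{n-1}$ and satisfies
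\[
(T_0-Q_1)\cdots(T_0-Q_\ell)=0,\qquad T_0T_1T_0T_1=T_1T_0T_1T_0.
\]
The type $B$ algebra of \cite{fb} is the case $(Q_1,Q_2)=(-Q,1)$, after changing the sign of $T_0$.

For a partition $\la$ of $n$, we write $S^\la$ for the Dipper--James Specht module for $\A_n$. Its composition factors have the form $D^\mu$, with $\mu$ an $e$-regular partition dominating $\la$. The module $S^{\la'}$ labelled by the conjugate partition is the dual of $S^\la$ twisted by an automorphism of $\A_n$, so one is irreducible if and only if the other is; see \cite{m} and \cite[\S2]{fb}.

For a multipartition $\bla=(\la^{(1)},\dots,\la^{(\ell)})$ of $n$, we write $S^{\bla}$ for the Specht module for $\mathcal H_n$ \cite{djm}. The node in row $x$ and column $y$ of $\la^{(j)}$ has \emph{residue} $Q_jq^{y-x}$. When the parameters are powers of $q$, we identify the residue $q^i$ with $i\in\Z/e\Z$.

\subsection{Beta-sets}

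For a partition $\la$ and $s\in\Z$, the \emph{beta-set} of \emph{charge} $s$ is
\[
B^s(\la)=\{\la_j-j+s\mid j\geq1\}.
\]
The elements of a beta-set $X$ are its \emph{beads}, the other integers are its \emph{gaps}, and $c(X)$ denotes its charge. The $j$th smallest gap of $B^s(\la)$ is $s+j-1-\la'_j$. Nodes of $\la$ correspond to pairs $g<b$ with $g$ a gap and $b$ a bead. The row of the node is determined by $b$, its column by $g$, and its hook length is $b-g$. A partition is an \emph{$e$-core} if no hook length is divisible by $e$; every partition counts as an $\infty$-core.

The \emph{signature} of a pair $(X,Y)$ of beta-sets is found by reading $\Z$ in increasing order, recording $+$ for each element of $X\setminus Y$ and $-$ for each element of $Y\setminus X$. Its \emph{excess}, the number of signs $+$ minus the number of signs $-$, is $c(X)-c(Y)$. We call $X$ and $Y$ \emph{separated} if the signature has the form
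\[
{+}^a{-}^b{+}^c\quad\text{or}\quad{-}^a{+}^b{-}^c,\qquad\text{with }a,b,c\geq0\text{ and }a+c\leq b.
\]
This is the weak separation condition of Leclerc and Zelevinsky \cite{lz}. Two consequences of the definition will be used.
\begin{itemize}
\item[(S1)] If $X,Y$ are separated and their signature has ${-}{+}{-}$ as a subsequence, then $c(X)\geq c(Y)$.
\item[(S2)] If a sequence has the displayed form, then so does every subsequence with the same excess.
\end{itemize}

\subsection{Known cases}

Set $\nu_{e,p}(h)=0$ if $e\nmid h$. Otherwise set $\nu_{e,p}(h)=1+\nu_p(h/e)$, reading this as $1$ if $p=\infty$. Fill each node of $\la$ with the value of $\nu_{e,p}$ on its hook length.

\begin{thm}[\cite{jm,l1,f1,f2,jlm,l2}]\label{typeA}
If $\la$ is an $e$-core, then $S^\la$ is irreducible. If $\la$ is $e$-regular, then $S^\la$ is irreducible if and only if the filling is constant on each column. If $2<e<\infty$, then $S^\la$ is irreducible if and only if, for each node with a non-zero entry, the filling is constant on its row or on its column.
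\end{thm}

\begin{thm}[\cite{dm}]\label{morita}
Group the parameters $Q_j$ according to their cosets in $\F^\times/\langle q\rangle$. Then $S^{\bla}$ is irreducible if and only if, for each coset, the Specht module labelled by the corresponding components of $\bla$ is irreducible.
\end{thm}

\begin{thm}[{\cite[\S3]{fb}}]\label{generic}
Suppose $e=\infty$, $\ell=2$ and $Q_1=q^tQ_2$, with $\F$ of any characteristic. Then $S^{(\la,\mu)}$ is irreducible if and only if $B^t(\la)$ and $B^0(\mu)$ are separated.
\end{thm}

\subsection{Branching}

Write $e_i$ for the $i$-restriction functor. Let $\la$ be a partition or bipartition with exactly $m$ removable $i$-nodes, and let $\la^{-i}$ be the result of removing them all. The branching rules give the following; see \cite[\S2]{fb} and \cite[Lemma 3.13]{fl1}.
\begin{itemize}
\item[(B1)] If $S^\la$ is irreducible, then so is $S^{\la^{-i}}$. The converse holds if $\la$ has no addable $i$-nodes.
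\item[(B2)] If $S^{\la^{-i}}$ is irreducible, then exactly one composition factor $D$ of $S^\la$, counted with multiplicity, has $e_i^mD\neq0$.
\end{itemize}
Indeed, (B2) holds because $[e_i^mS^\la]=m!\,[S^{\la^{-i}}]$, while $[e_i^mD]$ is divisible by $m!$ for every $D$.

\subsection{Affine Hecke algebras}

Let $\hA_n$ be the affine Hecke algebra, generated by $\A_n$ and commuting invertible elements $X_1,\dots,X_n$. Then $\mathcal H_n$ is a quotient of $\hA_n$, with $X_1\mapsto T_0$. We write $S^\la(Q)$ for the level one Specht module with parameter $Q$, regarded as an $\hA_n$-module.

All modules are finite-dimensional. The \emph{words} of an $\hA_n$-module are the simultaneous generalised eigenvalues of $X_1,\dots,X_n$, and its \emph{character} lists these with multiplicity. The words of $S^{\bla}$ are the residue sequences of the standard $\bla$-tableaux. We write $M^*$ for the dual with respect to the anti-automorphism fixing the generators, and $M\circ N$ for the module induced from the outer tensor product $M\boxtimes N$. The following facts can be found in \cite{g,gv}; see also \cite[Part I]{k} for the parallel degenerate theory.
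\begin{itemize}
\item[(A1)] The character of a module determines its composition factors. Irreducible modules are self-dual.
\item[(A2)] The product $\circ$ is associative and exact, the character of $M\circ N$ is the shuffle product of the characters of $M$ and $N$, and $(M\circ N)^*\cong N^*\circ M^*$.
\item[(A3)] (Mackey's theorem.) Let $P$ be an $\hA_m$-module and $L$ an $\hA_w$-module. The restriction of $P\circ L$ to $\hA_m\otimes\hA_w$ has a filtration with one layer for each $0\leq k\leq\min(m,w)$. Layer $k$ is induced from the module for $\hA_{m-k}\otimes\hA_k\otimes\hA_k\otimes\hA_{w-k}$ obtained by exchanging the middle factors of $\Res_{m-k,k}P\boxtimes\Res_{k,w-k}L$.
\end{itemize}
By (A1) and (A2), $S^{\bla}$ has the same composition factors as
\begin{equation}\label{prod}
S^{\la^{(1)}}(Q_1)\circ\dots\circ S^{\la^{(\ell)}}(Q_\ell),
\end{equation}
with the factors taken in any order.

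An irreducible module $M$ is \emph{real} if $M\circ M$ is irreducible.

\begin{thm}[{\cite[\S3.1]{kkko}}]\label{kkko}
Suppose $M$ and $N$ are irreducible and $M$ is real. Then $M\circ N$ has irreducible head and socle, and if these are isomorphic then $M\circ N$ is irreducible. In particular, $M\circ N$ is irreducible if $M\circ N\cong N\circ M$.
\end{thm}

This is proved in \cite{kkko} for ungraded modules over symmetric quiver Hecke algebras, over any field. It transfers to $\hA_n$ through the isomorphisms of \cite{bk,r2}, which are compatible with $\circ$. The last sentence follows because the hypothesis makes $M\circ N$ self-dual.

\begin{lemma}\label{real}
If $\rho$ is an $e$-core, then $S^\rho(Q)$ is real.
\end{lemma}

\begin{proof}
If $\rho$ has a removable $i$-node, then it has no addable $i$-node, and $\rho^{-i}$ is again an $e$-core. So (B1) and induction show that $S^{(\rho,\rho)}$ is irreducible when $Q_1=Q_2=Q$.
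\end{proof}

\subsection{Deformations}

\begin{lemma}\label{codim}
Let $R$ be a unique factorisation domain with fraction field $K$. Let $U,U'$ be modules for an $R$-algebra, free of finite rank over $R$, with $K\otimes U\cong K\otimes U'$. Suppose that for each prime element $\pi$ of $R$, the module $U$ becomes irreducible over the fraction field $k(\pi)$ of $R/\pi R$. Then $U\cong U'$.
\end{lemma}

\begin{proof}
Scale an isomorphism over $K$ so that its matrix $\phi$ has entries in $R$ with no common factor. Over $k(\pi)$ it gives a non-zero map out of an irreducible module, which is therefore injective. So no prime divides $\det\phi$, and $\det\phi$ is a unit.
\end{proof}

\section{Reduction to type $A$}\label{redsec}

\subsection{The main result}

\begin{thm}\label{main}
The Specht module $S^{\bla}$ for $\mathcal H_n$ is irreducible if and only if the following conditions hold.
\begin{enumerate}
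\item Each type $A$ Specht module $S^{\la^{(j)}}$ is irreducible.
\item Whenever $j\neq k$ and $t$ is an integer with $Q_j=q^tQ_k$, the beta-sets $B^t(\la^{(j)})$ and $B^0(\la^{(k)})$ are separated.
\item If $q=-1$, then whenever $j\neq k$ and $Q_j=\pm Q_k$, at least one of $\la^{(j)},\la^{(k)}$ is a $2$-core.
\end{enumerate}
\end{thm}

Condition (2) is a finite check, since for large $|t|$ one of the two beta-sets contains the other.

\begin{eg}
Take $e=3$, $Q_1=Q_2$ and $\bla=((3),(1^3))$. The signature for $t=0$ is ${+}{-}{-}{+}$, and for every other multiple of $3$ all the signs are equal. So $S^{\bla}$ is irreducible, although neither component is a $3$-core. For $e=2$, the bipartition $((2),(1^2))$ satisfies (1) and (2) but not (3).
\end{eg}

By Theorem \ref{morita} and rescaling, we may assume for the rest of this section that $Q_j=q^{s_j}$ for each $j$. We attach to $S^\la(q^s)$ the beta-set $B^s(\la)$. Call beta-sets $X,Y$ \emph{$e$-separated} if $X$ and $Y+t$ are separated for all $t$ with $q^t=1$. Condition (2) then says that the beta-sets attached to the factors of \eqref{prod} are pairwise $e$-separated.

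\subsection{Commuting Specht modules}

\begin{propn}\label{commute}
Suppose $M=S^\la(q^r)$ and $N=S^\mu(q^s)$ are irreducible and have $e$-separated beta-sets. Then $M\circ N\cong N\circ M$.
\end{propn}

\begin{proof}
We may assume $s=0$. Let $R$ be the localisation of the polynomial ring $\F[\hat q,\hat Q]$ at the ideal $(\hat q-q,\hat Q-q^r)$. Over $R$, with Hecke parameter $\hat q$, form
\[
U=S^\la(\hat Q)\circ S^\mu(1),\qquad U'=S^\mu(1)\circ S^\la(\hat Q).
\]
Over the fraction field these are irreducible with the same character, and so are isomorphic.

Let $\pi$ be a prime of $R$. If $\pi R=(\hat q-q)$, then $\hat Q$ is transcendental in $k(\pi)$, and $U$ is irreducible over $k(\pi)$ by Theorem \ref{morita}. Otherwise the image of $\hat q$ in $k(\pi)$ does not lie in $\F$, so it is not a root of unity. If $\hat Q$ is not a power of $\hat q$ in $k(\pi)$, then Theorem \ref{morita} applies again. If $\hat Q=\hat q^t$ in $k(\pi)$, then reduction modulo the maximal ideal gives $q^t=q^r$. Hence $B^t(\la)$ and $B^0(\mu)$ are separated, and $U$ is irreducible over $k(\pi)$ by Theorem \ref{generic}.

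Lemma \ref{codim} now gives $U\cong U'$, and we reduce modulo the maximal ideal.
\end{proof}

\begin{cory}\label{addcore}
Suppose a product $N$ of level one Specht modules is irreducible. Suppose $\rho$ is an $e$-core, and $B^s(\rho)$ is $e$-separated from the beta-set of each factor of $N$. Then $S^\rho(q^s)\circ N$ is irreducible.
\end{cory}

\begin{proof}
Each factor of $N$ is irreducible by (A2), and so commutes with $S^\rho(q^s)$ by Proposition \ref{commute}. Hence $N$ commutes with $S^\rho(q^s)$. Now apply Lemma \ref{real} and Theorem \ref{kkko}.
\end{proof}

\subsection{Runners}

Assume $e<\infty$. A \emph{runner} is a congruence class modulo $e$. For a beta-set $X$ and runners $i,j$, write $i\to_Xj$ if some gap on runner $i$ precedes some bead on runner $j$. Comparing the two gaps involved gives
\begin{equation}\label{ferrers}
i\to_Xj\ \text{ and }\ k\to_Xl\quad\Longrightarrow\quad i\to_Xl\ \text{ or }\ k\to_Xj.
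\end{equation}

Call runner $i$ \emph{flush} in $X$ unless $i\to_Xi$. Thus $X$ represents an $e$-core exactly when all runners are flush. A non-flush runner $i$ is \emph{horizontal} if $i\to_Xj$ holds only for $j=i$, and \emph{vertical} if $j\to_Xi$ holds only for $j=i$.

A non-flush runner has a gap $g$ and a bead $g+e$. The positions between them are all gaps if the runner is horizontal, and all beads if it is vertical. Hence
\begin{equation}\label{all}
i\text{ horizontal}\ \Rightarrow\ j\to_Xi\text{ for all }j;\qquad i\text{ vertical}\ \Rightarrow\ i\to_Xj\text{ for all }j.
\end{equation}

\begin{lemma}\label{opp}
Suppose $i\to_Xj$ and $j\to_Yi$. Suppose also that either $i=j$, or runners $i$ and $j$ are flush in both $X$ and $Y$. Then $X$ and $Y$ are not $e$-separated.
\end{lemma}

\begin{proof}
In $X$, let $g$ be the first gap on runner $i$ and $b$ the last bead on runner $j$. In $Y$, let $g'$ be the first gap on runner $j$ and $b'$ the last bead on runner $i$. Then $g<b$ and $g'<b'$.

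Put $t=b-g'$, which is a multiple of $e$. Under either hypothesis we have $g\in Y+t$ and $b'+t\notin X$. So the positions $g<b<b'+t$ contribute ${-}{+}{-}$ to the signature of $(X,Y+t)$. If $X$ and $Y$ were $e$-separated, (S1) would give $c(X)-c(Y)\geq b-g'$. By symmetry we would also have $c(Y)-c(X)\geq b'-g$. Adding these gives $0\geq(b-g)+(b'-g')$, which is false.
\end{proof}

\begin{lemma}\label{vert}
Suppose $X$ and $Y$ are $e$-separated. If runner $i$ is vertical in $X$, then there is no $j$ with $j\to_Yi$. If runner $i$ is horizontal in $X$, then there is no $j$ with $i\to_Yj$.
\end{lemma}

\begin{proof}
Suppose runner $i$ is vertical in $X$. Let $g$ be the first gap of $X$, and $b$ its last bead on runner $i$. Then $g<b$, and every gap of $X$ before $b$ is on runner $i$. Translate $Y$ by a multiple of $e$ so that its last bead on runner $i$ is $g$.

In the signature of $(X,Y)$, position $g$ contributes $-$, position $b$ contributes $+$, and no other position before $b$ contributes $-$. If $j\to_Yi$ for some $j$, then $Y$ has a gap before $g$, and this contributes $+$. The signature then begins ${+}^a{-}{+}$ with $a\geq1$, so $X$ and $Y$ are not separated; contradiction.

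The second statement follows from the first, by applying $X\mapsto\{-x\mid x\notin X\}$ to both sets.
\end{proof}

\begin{cory}\label{two}
Suppose $2<e<\infty$ and $\bla$ satisfies conditions (1) and (2) of Theorem \ref{main}. Then at most two components of $\bla$ are not $e$-cores. If there are two, then each has exactly one non-flush runner, and this is horizontal for one component and vertical for the other.
\end{cory}

\begin{proof}
Given a non-flush runner, apply Theorem \ref{typeA} to the node defined by its first gap and its last bead. This shows that the runner is horizontal or vertical. By \eqref{all}, a beta-set has at most one runner of each kind. By \eqref{all} and Lemma \ref{vert}, two $e$-separated beta-sets cannot both have a horizontal runner, and cannot both have a vertical runner.
\end{proof}

\subsection{Two components which are not cores}

Throughout this subsection, we assume that $2<e<\infty$, and that $M=S^\la(q^r)$ and $N=S^\mu(q^s)$ are irreducible with $e$-separated beta-sets $X$ and $Y$. We assume that $X$ has a unique non-flush runner $u$, which is horizontal, and that $Y$ has a unique non-flush runner $v$, which is vertical.

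Let $Z=B^s(\rho)$ be obtained from $Y$ by sliding the beads on runner $v$ to the earliest available positions, so that $\rho$ is the $e$-core of $\mu$. Then
\begin{equation}\label{nov}
\text{there is no $j$ with }j\to_Xv\text{ or }j\to_Zv.
\end{equation}
This holds for $X$ by Lemma \ref{vert}, and for $Z$ by construction.

\begin{lemma}\label{XZ}
$X$ and $Z$ are $e$-separated.
\end{lemma}

\begin{proof}
Translate $Y$ and $Z$ by the same multiple of $e$. The runners other than $v$ contribute the same sequence $\sigma$ to the signatures of $(X,Y)$ and $(X,Z)$. Runner $v$ contributes the same excess $d$ to both. It is flush in $X$ and $Z$, so it contributes exactly $|d|$ signs for $(X,Z)$, all equal.

In either signature, a $+$ from runner $v$ comes from a bead of $X$, so by \eqref{nov} it precedes every $-$. A $-$ from runner $v$ comes from a bead of $Y$ or $Z$. Such a bead precedes all gaps of these sets on other runners, so this $-$ precedes every $+$ of $\sigma$.

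Hence the signature of $(X,Z)$ is ${+}^d\sigma$ if $d\geq0$, and ${-}^{|d|}\sigma$ if $d<0$. In both cases it is a subsequence of the signature of $(X,Y)$ with the same excess, and (S2) applies.
\end{proof}

By a \emph{word} of a skew shape we mean the residue sequence of one of its standard tableaux. Residues are computed using the charge $r$ for $\la$, and the charge $s$ for $\mu$ and $\rho$.

\begin{lemma}\label{words}
Suppose $\alpha\subseteq\la$ and $\beta\subseteq\rho\subsetneq\gamma\subseteq\mu$. Then no word of $\gamma/\rho$ is a shuffle of a word of $\la/\alpha$ and a word of $\rho/\beta$.
\end{lemma}

\begin{proof}
Suppose $\mathbf w$ is such a word. For a skew shape, let $n_j$ be the number of nodes of residue $j$ minus the number of nodes of residue $j+1$. This is the net number of beads gained by runner $j$ when these nodes are added. We have
\[
n_j(\gamma/\rho)=n_j(\la/\alpha)+n_j(\rho/\beta)\qquad\text{for all }j.
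\]

Since $\alpha\subseteq\la$, there is a bijection from $X\setminus B^r(\alpha)$ to $B^r(\alpha)\setminus X$ which sends each element $b$ to a smaller element $g$. For each such pair, draw an arrow from the runner of $g$ to the runner of $b$; this is an instance of $\to_X$. Do the same for $\beta\subseteq\rho$, obtaining instances of $\to_Z$. In the resulting directed multigraph $\Gamma$, the in-degree of $j$ minus its out-degree equals $n_j(\gamma/\rho)$. By \eqref{nov}, we get $n_v(\gamma/\rho)\leq0$.

Let $d$ be the number of gaps of $Y$ before its last bead on runner $v$. The first $d$ gaps of $Y$ lie on runner $v$, as do the first $d$ gaps of $Z$, and the later gaps of $Y$ and $Z$ coincide. Since $\rho\subseteq\gamma\subseteq\mu$, these are also the later gaps of $B^s(\gamma)$. Thus $n_v(\gamma/\rho)$ counts those of the first $d$ gaps of $B^s(\gamma)$ which are not on runner $v$. As $n_v(\gamma/\rho)\leq0$, there are none.

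It follows that $n_j(\gamma/\rho)=0$ for all $j$, and that each non-empty column of $\gamma/\rho$ has residue $v$ at the top and $v+1$ at the bottom. In particular,
\begin{equation}\label{ends}
\mathbf w\text{ begins with }v\text{ and ends with }v+1.
\end{equation}

Each vertex of $\Gamma$ now has equal in-degree and out-degree, so each arrow lies on a directed cycle. We claim that every arrow is a loop at $u$ coming from $X$. Runner $u$ is horizontal in $X$, so by Lemmas \ref{vert} and \ref{XZ} these loops are the only arrows leaving $u$. It therefore suffices to show that the relations $\to_X$ and $\to_Z$ together admit no cycle avoiding $u$.

Suppose there is such a cycle, and take a shortest one. It is not a loop, because the runners involved are flush in $X$ and $Z$. It cannot have two arrows from the same relation, because \eqref{ferrers} would then give a shorter cycle. So it has the form $i\to_Xj\to_Zi$, which contradicts Lemmas \ref{opp} and \ref{XZ}. This proves the claim.

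Hence $\beta=\rho$, so $\mathbf w$ is a word of $\la/\alpha$. Moreover, $B^r(\alpha)$ differs from $X$ only on runner $u$, and only from the first gap of $X$ on that runner onwards. Beyond that gap, all beads of both sets lie on runner $u$. So each non-empty row of $\la/\alpha$ begins with residue $u+1$ and ends with residue $u$, and the same is true of $\mathbf w$. Comparing with \eqref{ends} gives $v=u+1$ and $u=v+1$ in $\Z/e\Z$, which is impossible for $e>2$.
\end{proof}

\begin{propn}\label{noncore}
$M\circ N$ is irreducible.
\end{propn}

\begin{proof}
The module $P=M\circ S^\rho(q^s)$ is irreducible, by Lemma \ref{XZ} and Corollary \ref{addcore}.

Put $w=|\mu|-|\rho|$. The restriction of $N$ to $\hA_{|\rho|}\otimes\hA_w$ has a non-zero summand on which the first factor has the central character given by the residues of $\rho$. Since $\rho$ is a core, it is the only partition with these residues. So an irreducible submodule of this summand has the form $S^\rho(q^s)\boxtimes L$, where every word of $L$ is a word of $\mu/\rho$. As $N$ is irreducible, it is a quotient of $S^\rho(q^s)\circ L$. Therefore $U=M\circ N$ is a quotient of $P\circ L$.

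By Proposition \ref{commute}, (A1) and (A2), $U$ is self-dual, so it also embeds in $(P\circ L)^*$. Frobenius reciprocity and duality now give
\[
\End(U)\hookrightarrow\Hom\big(P\circ L,(P\circ L)^*\big)\cong\Hom\big(\Res(P\circ L),P\boxtimes L\big).
\]
Suppose layer $k$ of the filtration in (A3) has a non-zero map to $P\boxtimes L$. Apply Frobenius reciprocity again, and compare the actions of the third tensor factor. We find a word of length $k$ which is both a final segment of a word of $P$ and an initial segment of a word of $L$. By Lemma \ref{words}, $k=0$. Layer $0$ is the irreducible module $P\boxtimes L$, so $\End(U)=\F$.

Finally, let $D$ be an irreducible quotient of $U$. By self-duality $D$ embeds in $U$, so $U$ has an endomorphism with image isomorphic to $D$. This endomorphism is a non-zero scalar, and so $U\cong D$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

Suppose $S^{\bla}$ is irreducible. By exactness, each factor of \eqref{prod} is irreducible, and so is the product of any two factors. In particular (1) holds.

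Suppose $Q_j=q^tQ_k$. The product $S^{\la^{(j)}}(q^t)\circ S^{\la^{(k)}}(1)$ is a specialisation of the corresponding product over $\F[\hat q^{\pm1}]$. The latter must therefore be irreducible over $\F(\hat q)$, and Theorem \ref{generic} gives (2).

For (3), let $q=-1$. Transposing tableaux shows that $S^\mu(Q)$ and $S^{\mu'}(Q)$ have the same character. So conjugating one component of $\bla$ preserves irreducibility. Since
\[
B^s(\mu')=\{2s-1-x\mid x\notin B^s(\mu)\},
\]
a runner is flush for $\mu'$ exactly when the other runner is flush for $\mu$. If two components were not $2$-cores, we could therefore arrange for the same runner to be non-flush in both. This contradicts (2), by Lemma \ref{opp} with $i=j$.

Conversely, suppose (1)--(3) hold. Consider the factors of \eqref{prod} labelled by partitions which are not $e$-cores. There are none if $e=\infty$, and at most one if $e=2$. If $2<e<\infty$, their product is irreducible by Corollary \ref{two} and Proposition \ref{noncore}. So their product is irreducible in every case. Corollary \ref{addcore} allows us to multiply by the remaining factors one at a time.\qed

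\section{The case $e=2$ in type $A$}\label{e2sec}

\subsection{The main result}

From now on $q=-1$, so that $p$ is odd or infinite. By Theorem \ref{typeA}, it remains to consider \emph{doubly-singular} partitions, meaning those $\la$ for which neither $\la$ nor $\la'$ is $2$-regular.

Given such a $\la$, let $a$ be maximal with $\la_a-\la_{a+1}\geq2$, let $b$ be maximal with $\la_b=\la_{b+1}>0$, and let $c$ be maximal with $\la_{a+c}>0$. Following \cite{fl2}, $\la$ is an \emph{FM-partition} if:
\begin{itemize}
\item $\la_j-\la_{j+1}\leq1$ for all $j\neq a$;
\item $\la_b\geq a-1\geq b$;
\item $\la_1>\dots>\la_c$;
\item all addable nodes have the same residue, except that those in the first row and first column are exempt when $c=0$.
\end{itemize}

\begin{thm}\label{main2}
Suppose $q=-1$ and $\la$ is doubly-singular. Then $S^\la$ is irreducible if and only if $\la$ is a $2p$-core and one of $\la,\la'$ is an FM-partition.
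\end{thm}

The $2p$-core condition is vacuous when $p=\infty$. The ``only if'' part is due to Fayers and Lyle \cite{f3,fl2}, so our task is the ``if'' part.

Call a partition $\la$ \emph{broad} if
\begin{equation}\label{shape}
\la'=(a^k,m_1,\dots,m_r),\qquad a>m_1>\dots>m_r>0,\qquad m_j-m_{j+1}\text{ odd for }j<r,
\end{equation}
where $r\geq0$ and $k\geq\max(1,a-1)$. Write $h(\la)=k+r+a-1$ for the largest hook length. We shall deduce Theorem \ref{main2} from the following result.

\begin{propn}\label{broad}
If $\la$ is broad and $h(\la)<2p$, then $S^\la$ is irreducible.
\end{propn}

\subsection{Tilting modules}

Let $G$ be the quantum general linear group of rank $a$ over $\F$ at $q=-1$, with natural module $V$. For a dominant weight $\kappa\in\Z^a$, write $L(\kappa)$, $\Delta(\kappa)$, $\nabla(\kappa)$ and $T(\kappa)$ for the irreducible, Weyl, dual Weyl and indecomposable tilting modules of highest weight $\kappa$. The \emph{width} of a weight is its largest entry minus its smallest. A \emph{Steinberg weight} is a dominant weight $\kappa$ with $\kappa_j-\kappa_{j+1}$ odd for all $j<a$.

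We need the following standard facts, for which we refer to \cite[Chapters 3 and 4, and the Appendix]{d} and \cite{dps}.
\begin{itemize}
\item[(G1)] The exterior powers $\Lambda^jV$ are tilting, and tensor products of tilting modules are tilting.
\item[(G2)] If $L(\kappa)$ and $L(\eta)$ lie in the same block, then the multisets of parities of $\kappa_j-j$ and of $\eta_j-j$ agree. In particular, the Steinberg weights form a union of blocks.
\item[(G3)] If $\kappa$ is a Steinberg weight with $\kappa_1-\kappa_a+a-1\leq2p$, then $\Delta(\kappa)$ is irreducible. (Use Steinberg's tensor product theorem. The classical factor has highest weight in the closure of the fundamental alcove.)
\item[(G4)] If $\nu_{2,p}$ is constant on the hook lengths in each row of a partition $\tau$ with at most $a$ parts, then $\Delta(\tau)$ is irreducible. This follows from the sum formula of \cite{jm}.
\item[(G5)] The functor $W=\Hom_G(V^{\otimes n},-)$ takes $G$-modules to $\A_n$-modules, and $W(\nabla(\la))\cong S^\la$ for partitions $\la$ of $n$ with at most $a$ parts. A primitive idempotent $\epsilon_\mu\in\A_n$ belonging to $D^\mu$ cuts out $T(\mu)$ from $V^{\otimes n}$ if $\mu$ has at most $a$ parts, and acts as zero otherwise. In the former case $\epsilon_\mu W(M)\cong\Hom_G(T(\mu),M)$, naturally in $M$.
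\item[(G6)] If $\xi$ is a partition of $n-r$ with at most $a$ parts, then $W(\nabla(\xi)\otimes V^{\otimes r})$ is a quotient of $\Ind_{\A_{n-r}}^{\A_n}S^\xi$. (In rank at least $n$ the two are isomorphic, since the Schur functor turns tensor products into induction. Truncation to rank $a$ is surjective on homomorphisms from a $\Delta$-filtered module to a $\nabla$-filtered module.)
\end{itemize}

The next lemma adapts a familiar argument with the Steinberg module; compare \cite[II.11]{j}.

\begin{lemma}\label{exact}
Suppose $\mu_1>\dots>\mu_a$, and $M\to M'$ is a surjection of $G$-modules. Suppose every weight of $M$ has width at most $N$, where $N+2a-2\leq2p$. Then
\[
\Hom_G(T(\mu),M)\longrightarrow\Hom_G(T(\mu),M')
\]
is surjective. In particular, $T(\mu)$ is projective if $p=\infty$.
\end{lemma}

\begin{proof}
Let $J$ be the set of $j<a$ for which $\mu_j-\mu_{j+1}$ is even. Put
\[
\kappa=\mu-\sum_{j\in J}(1^j,0^{a-j}),\qquad E=\bigotimes_{j\in J}\Lambda^jV.
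\]
Then $\kappa$ is a Steinberg weight, and $T(\kappa)\otimes E$ is a tilting module of highest weight $\mu$. So it has $T(\mu)$ as a summand, and it suffices to show that
\[
\Hom_G(T(\kappa),M\otimes E^*)\longrightarrow\Hom_G(T(\kappa),M'\otimes E^*)
\]
is surjective.

By (G2), we may replace $M\otimes E^*$ and $M'\otimes E^*$ by their summands $C$ and $C'$ lying in the Steinberg blocks. Every weight of $C$ has width at most $N+a-1$. So by (G3), each composition factor $L(\eta)$ of $C$ equals both $\Delta(\eta)$ and $\nabla(\eta)$. Since $\operatorname{Ext}^1_G(\Delta(\eta),\nabla(\eta'))=0$ for all $\eta,\eta'$, the module $C$ is semisimple. Hence $C\to C'$ splits.
\end{proof}

\subsection{Broad partitions}

We shall twice use the following observation.
\begin{itemize}
\item[$(*)$] Suppose $[S:D]=1$, every irreducible quotient of $S$ is isomorphic to $D$, and $S$ has a submodule isomorphic to $D$. Then $S\cong D$.
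\end{itemize}
Indeed, the head of $S$ is $D$. The submodule cannot lie in the radical, so it generates $S$.

\begin{proof}[Proof of Proposition \ref{broad}]
We prove the whole proposition first for $p=\infty$, and then for finite $p$. In each case we use induction on $n=|\la|$, with notation as in \eqref{shape}. The case $a=1$ is trivial, so assume $a\geq2$.

Suppose $r=0$, so that $\la=(k^a)$. Conjugating if $k=a-1$, we may assume $k\geq a$. Unless $\la$ is now a single row, the restriction of $S^\la$ to $\A_{n-1}$ is $S^{(k^{a-1},k-1)}$, whose label is broad with the same largest hook length. This restriction is irreducible by induction, and so $S^\la$ is irreducible. Assume from now on that $r\geq1$.

\medskip\noindent\emph{Step 1. If $D^\mu$ is a quotient or a submodule of $S^\la$, then $\mu$ has $a-1$ or $a$ parts.}

Since $\mu$ dominates $\la$, it has at most $a$ parts. Let $\delta$ be the $2$-core $(a-1,a-2,\dots,1)$. Call a module \emph{deep} if its restriction to $\A_{|\delta|}$ has $S^\delta$ as a composition factor. The module $S^\delta$ is alone in its block, so the branching rule shows that $S^\kappa$ is deep exactly when $\delta\subseteq\kappa$. In particular, if $D^\mu$ is deep then $\delta\subseteq\mu$. So it suffices to show that the quotients and submodules in question are deep.

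Let $\kappa$ consist of the first few columns of $\la$. The usual generator of $S^\la$ generates an $\A_{|\kappa|}$-submodule isomorphic to $S^\kappa$. This is the bottom term of the branching filtration \cite[\S6.1]{m}, where the labels are conjugate to ours. Hence every irreducible quotient of $S^\la$ receives a non-zero $\A_{|\kappa|}$-homomorphism from $S^\kappa$.

Take $\kappa=(k^a)$. This is broad, so $S^\kappa$ is irreducible by induction. It contains $\delta$, because $k\geq a-1$. So every irreducible quotient of $S^\la$ is deep.

The first $a-1$ rows of $\la$ also form a broad partition containing $\delta$, whose Specht module is irreducible by induction. The same argument therefore shows that every irreducible quotient of $S^{\la'}$ is deep. The twisted duality exchanging $S^\la$ and $S^{\la'}$ preserves deepness, since $\delta'=\delta$. So every irreducible submodule of $S^\la$ is deep.

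\medskip\noindent\emph{Step 2. $\Delta(\la)=L(\la)=\nabla(\la)$.}

Up to a power of the determinant, $\Delta(\la)$ is $\Delta(\tau)$ with $\tau'=(m_1,\dots,m_r)$. The hook lengths of $\tau$ are less than $2p$. They have constant parity along each row, because the parity of $m_j-j$ is constant. Now apply (G4).

\medskip\noindent\emph{Step 3. The case $p=\infty$.}

If $\mu$ is $2$-regular with $a-1$ or $a$ parts, then $T(\mu)$ is indecomposable and projective by Lemma \ref{exact}. So these modules are the projective covers of distinct irreducible modules. Summing over all such $\mu$, and using (G5) and Step 2, we get
\[
\sum_\mu[S^\la:D^\mu]=\sum_\mu\dim\Hom_G(T(\mu),L(\la))\leq1.
\]
By Step 1 and $(*)$, $S^\la$ is irreducible.

\medskip\noindent\emph{Step 4. If $p<\infty$, then $S^\la$ is self-dual.}

Let $R$ be the localisation of $\Z[\hat q]$ at $(p,\hat q+1)$. The Specht module over $R$ and its dual are isomorphic over $\mathbb Q(\hat q)$. Let $\pi$ be a prime of $R$. If $\hat q$ is not a root of unity in $k(\pi)$, the Specht module is irreducible there.

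Otherwise $k(\pi)$ has characteristic zero, and $\hat q$ has order $2p^j$ for some $j\geq0$. For $j=0$ the Specht module is irreducible by the case $p=\infty$. For $j\geq1$ it is irreducible because $h(\la)<2p$ makes $\la$ a $2p^j$-core. Now apply Lemma \ref{codim} and specialise.

\medskip\noindent\emph{Step 5. The case $p<\infty$.}

Let $\xi$ be obtained from $\la$ by removing the nodes $(m_j,k+j)$ for $1\leq j\leq r$. These all have the same residue $i$. The partition $\xi$ is broad with $h(\xi)\leq h(\la)$. So $S^\xi$ is irreducible by induction, and $\nabla(\xi)$ is tilting by the argument of Step 2.

Let $M$ be the summand of the tilting module $\nabla(\xi)\otimes V^{\otimes r}$ belonging to the parity class of $\la$ in (G2). Its Weyl factors are labelled by the partitions with at most $a$ parts obtained by adding $r$ addable $i$-nodes to $\xi$. Apart from the nodes of $\la/\xi$, the only addable node that $\xi$ can have in the first $a$ rows is in row $1$. So $\la$ is the least dominant of these labels, and there is a surjection $M\to\Delta(\la)=\nabla(\la)$.

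All weights of $M$ have entries between $k$ and $k+r+1$. Since $k\geq a-1$, we have
\[
(r+1)+2a-2\leq h(\la)+1\leq2p.
\]
By Lemma \ref{exact} and (G5), the cokernel of $W(M)\to S^\la$ has no composition factor $D^\mu$ for which $\mu$ has $a-1$ or $a$ parts. By Step 1 this cokernel has no irreducible quotient, so it is zero. By (G6), $S^\la$ is therefore a quotient of $\Ind S^\xi$.

Let $D$ be any irreducible quotient of $S^\la$. Then $S^\xi$ embeds in the restriction of $D$, and comparing residues shows that it embeds in $e_i^rD$. If $\xi$ has exactly $s$ removable $i$-nodes, it follows that $e_i^{r+s}D\neq0$.

Now $\la$ has exactly $r+s$ removable $i$-nodes, and $\la^{-i}=\xi^{-i}$ labels an irreducible Specht module by (B1). So (B2) shows that $D$ is uniquely determined and that $[S^\la:D]=1$. By Step 4, $D$ also embeds in $S^\la$. Hence $S^\la\cong D$ by $(*)$.
\end{proof}

\subsection{Proof of Theorem \ref{main2}}

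We first reduce to the case $c=0$.

\begin{lemma}\label{dropc}
Suppose $\la$ is an FM-partition with $c>0$, whose addable nodes have residue $i+1$. Then $\la^{-i}$ is an FM-partition with $c$ reduced by $1$. If $\la$ is a $2p$-core, then so is $\la^{-i}$.
\end{lemma}

\begin{proof}
The rows of $\la$ below row $a$ are $(c,c-1,\dots,1)$. Each removable node outside row $a$ lies directly above an addable node, so it has residue $i$ and is removed. If $\la_{a-1}>\la_a$, the removable node in row $a$ is next to an addable node, and is removed too.

It follows that row $a$ is the only place where consecutive parts of $\la^{-i}$ differ by $2$ or more, and that the rows below it are $(c-1,\dots,1)$. Since $c\leq b<a$, each of the first $c-1$ rows loses a node, so these rows are still strictly decreasing.

Next we show that $\la_b$ is the smallest repeated part of $\la^{-i}$. This is clear if row $b+1$ is unchanged, since then $b+1=a$. Otherwise each of the rows $b+1,\dots,a$ loses a node. The node $(b,\la_b+1)$ then has residue $i$, so it is not addable. Hence $b\geq2$ and $\la_{b-1}=\la_b$, and these two rows are unchanged. Thus $\la^{-i}$ is doubly-singular and satisfies the first three conditions of the definition.

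An addable $(i+1)$-node of $\la^{-i}$ must be an addable node of $\la$ which is not adjacent to a removed node. The addable node in row $a+1$ is directly to the right of a removed node, and so is the one in row $1$ if $c\geq2$. Every other addable node is directly below a removed node. So the only possibility is the node in row $1$ when $c=1$, and this node is exempt. Hence $\la^{-i}$ is an FM-partition.

Finally, $\la$ has no addable $i$-nodes. So the beta-set of $\la^{-i}$ is obtained from that of $\la$ by exchanging the two runners, and this preserves the even hook lengths.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
Suppose $\la$ is an FM-partition and a $2p$-core. We must show that $S^\la$ is irreducible. By Lemma \ref{dropc} and (B1), we may assume $c=0$.

Then $\la$ has the form \eqref{shape} with $k=\la_a\geq2$; the parity condition there says that the addable nodes $(m_j+1,k+j)$ have the same residue. Let $t\geq0$ be maximal such that $m_j=a-j$ for $1\leq j\leq t$. Then $\la_b=k+t$, so $k+t\geq a-1$.

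We claim that $h=k+r+a-1$ is less than $2p$. The beta-set $B^a(\la)$ has gaps at $0,\dots,k-1$ and beads at $k$ and $h$, with no two consecutive gaps between these beads. If $2p\leq k$, then the gap $k-2p$ and the bead $k$ give a hook of length $2p$. If $k<2p\leq h$, then one of $2p$ and $2p+1$ is a bead, and together with the gap $0$ or $1$ it gives such a hook. The claim follows.

It now suffices to show that $S^\la$ is irreducible whenever $\la$ has the form \eqref{shape} with $k\geq1$, $k+t\geq a-1$ and $h<2p$. We use downward induction on $k$. If $k\geq a-1$, this is Proposition \ref{broad}.

Otherwise $t\geq1$, so $m_1=a-1$. Define $\kappa$ by
\[
\kappa'=(a^{k+1},m_2+1,\dots,m_r+1).
\]
Then $\kappa$ has the form \eqref{shape}, with the same $a$ and $h$, with $k$ increased by $1$, and with $t$ decreased by at most $1$. So $S^\kappa$ is irreducible by induction. The removable nodes of $\kappa$ are exactly the nodes of $\kappa/\la$, and they all have the same residue $i$. Thus $\la=\kappa^{-i}$, and $S^\la$ is irreducible by (B1).
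\end{proof}

\end{document}
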